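\documentclass[reqno, 11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath, amssymb}

\title[Exact Transport Asymptotics for Random Word Models]{Exact Transport Asymptotics for the Random Dimer Model and Random Word Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\rr}{\mathfrak{r}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\maketitle

\section{Abstract}

We prove that the mean square displacement in the random dimer model with potential $\pm\lambda$ is almost surely asymptotic to $Ct^{3/2}$ if $0<\lambda<1$ and to $Ct$ if $\lambda=1$. These are the growth laws predicted by Dunlap, Wu and Phillips in 1990. No average over time or disorder is taken, the constants are given by explicit integrals, and the rescaled wave packet has a non-random limit shape. The results follow from an asymptotic formula, with a power saving in the error, for every random word model with an elliptic or an unbalanced parabolic critical energy. We also determine the upper transport exponents of all bounded random word models with two non-commuting words.

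\section{Introduction}

We study the spreading of the wave packet $\psi_t=e^{-itH_\omega}\delta_0$ for operators on $\ell^2(\mathbb Z)$ of the form
$$H_\omega\psi(n)=\psi(n+1)+\psi(n-1)+V_\omega(n)\psi(n),$$
where $V_\omega$ is a concatenation of independent random words of bounded length and size. We always assume that the support of the word distribution contains two words $w_0,w_1$ with $w_0w_1\neq w_1w_0$. Details are in Section~\ref{sec:model}. Spreading is measured by the moments
$$M_q(t)=M_q^+(t)+M_q^-(t),\qquad M^\pm_q(t)=\sum_{\pm n>0}|n|^q|\psi_t(n)|^2,\qquad q>0 .$$

These operators almost surely have pure point spectrum, and they are dynamically localized away from a finite set of energies \cite{DBG,DSS}. Rangamani \cite{R} strengthened the latter to exponential dynamical localization in expectation. All transport is therefore produced near the excluded energies, and our aim is to compute it.

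The basic example is the random dimer model, whose words are $(\lambda,\lambda)$ and $(-\lambda,-\lambda)$ with probabilities $p\in(0,1)$ and $1-p$. Dunlap, Wu and Phillips \cite{DWP} predicted that $M_2(t)$ grows like $t^{3/2}$ for $0<\lambda<1$ and like $t$ for $\lambda=1$. Krapivsky and Luck \cite{KL} extended the prediction to other moments and proposed scaling forms for the averaged density, on the length scales $t$ and $t^{2/3}$ respectively.

For $\lambda<1$, $\lambda\ne1/\sqrt2$, the exponent is known in an averaged sense. Jitomirskaya, Schulz-Baldes and Stolz \cite{JSS} proved the almost sure lower bound $T^{q-1/2-\varepsilon}$ for the time average of $M_q$. Jitomirskaya and Schulz-Baldes \cite{JS} proved the upper bound $T^{q-1/2+\varepsilon}$, $q\geq1/2$, for its average over time and disorder. Both results hold for polymer models under non-resonance and non-degeneracy conditions. For $\lambda=1$ the critical transfer matrices generate a unipotent group, and we know of no earlier proof even of the exponent. Transport bounds for other operators with such energies appear in \cite{DKS,LWZ}.

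Three difficulties arise in going from exponents to asymptotics. First, the energies that matter at time $t$ are those whose localization length is comparable to the distance travelled, so neither ballistic motion nor localization is a good approximation. We show that they are described by the equations that Berezinskii \cite{B} derived for weak white noise. Second, an almost sure statement requires different energies to decorrelate, even when the rotation angles of the words are resonant. We obtain this by choosing coordinates in which the reflection coefficient of a word is centered. Third, the time average has to be removed, which we do with an estimate on the current. The jump process representation of Berezinskii's equations, and the idea that decorrelation in frequency produces self-averaging, come from the theory of randomly layered media; see \cite{FGPS}. Our a priori bounds follow the strategy of \cite{DT,JS}.

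Below, $I(q,\beta)$ is the model-independent integral \eqref{eq:I}. It is finite and positive wherever it appears.

\begin{thm}\label{thm:dimer}
In the random dimer model with $0<\lambda\le1$, for each $q>1/2$ we have $t^{-\beta}M_q(t)\to C_q$ almost surely and in $L^1$, where
\begin{align*}
\beta&=q-\tfrac12, & C_q&=\frac{(2\sqrt{1-\lambda^2})^{\beta}\,I(q,\beta)}{\pi\,\Gamma(\beta+1)\,\lambda\sqrt{2p(1-p)}} &&\text{if }\lambda<1,\\
\beta&=\tfrac{2q-1}{3}, & C_q&=\frac{2^q\,I(q,\beta)}{3\pi\,\Gamma(\beta+1)\,(p(1-p))^{(q+1)/3}} &&\text{if }\lambda=1.
\end{align*}
\end{thm}

For a general model, call an energy $E_c$ \emph{elliptic} if the word transfer matrices at $E_c$ lie in a compact group. Call it \emph{parabolic} if it is not elliptic and these matrices have the form $\pm\left(\begin{smallmatrix}1&\alpha_w\\0&1\end{smallmatrix}\right)$ in a common real basis. Energies of these two kinds are called \emph{critical}; there are finitely many. A parabolic energy is \emph{balanced} if $\E\alpha_w=0$, and all other critical energies are \emph{regular}.

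Put $d=1$ at an elliptic energy and $d=2$ at a regular parabolic one. In Section~\ref{sec:transfer} we attach to each regular $E_c$ a number $b\neq0$ and a bounded weight $W\ge0$ of mean one. The weight depends only on the word containing the origin and on the position of the origin in it. We show there that the Lyapunov exponent satisfies $\gamma(E_c+bk^d)\sim gk^{2r}$ as $k\to0$, for some $g>0$ and some integer $r\geq1$. Set
$$h=2r+d-1,\qquad \beta_{E_c}(q)=\frac{2rq-1}{h}.$$
Let $\beta(q)$ be the largest of the following numbers: $0$; the $\beta_{E_c}(q)$ with $E_c$ regular; and, if there is a balanced energy, $\frac23(q-1)$.

\begin{thm}\label{thm:exp}
For every random word model and every $q>0$,
$$\limsup_{t\to\infty}\frac{\log(1+\E M_q(t))}{\log t}=\beta(q).$$
\end{thm}

The main theorem is the following.

\begin{thm}\label{thm:main}
Suppose that there is a regular critical energy.
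\begin{enumerate}
\item[(a)] Let $\beta=\beta(q)>0$, which is the case for all $q>1/2$. There is $c>0$ such that for large $T$
$$\E\Big[\sup_{T\le t\le 2T}\big|t^{-\beta}M^\pm_q(t)-\tfrac12C_q\big|\Big]\le T^{-c},\qquad
C_q=\sum_{E_c}\frac{2\,W\,(2g)^{\beta-q}\,(d|b|)^{\beta}}{\pi\,d\,h\,\Gamma(\beta+1)}\,I(q,\beta).$$
The sum runs over the regular $E_c$ with $\beta_{E_c}(q)=\beta$, and it is not empty. In particular, $t^{-\beta}M_q(t)\to C_q$ almost surely and in $L^1$.
\item[(b)] Among the regular energies take the smallest $d$, and then the largest $r$. Almost surely, for all $f\in C_c(\R\setminus\{0\})$,
$$\lim_{t\to\infty}t^{1/h}\sum_n f\big(n/t^{2r/h}\big)|\psi_t(n)|^2=\int f\,d\mu,$$
where $\mu$ is the unique even measure on $\R\setminus\{0\}$ with $\int|x|^qd\mu=C_q$ for all large $q$.
\end{enumerate}
\end{thm}

\begin{rmk}
For dimers, (b) proves the scaling forms of \cite{KL} in the sense of vague convergence, with a non-random $\mu$. For $p=1/2$, Theorem~\ref{thm:dimer} says that the amplitudes at $\lambda=0.6$ and $\lambda=0.8$ have ratio $(4/3)^{q+1/2}$. This is about $1.54$ for $q=1$ and $2.05$ for $q=2$, and the numerical fits in \cite{KL} give $1.5$ and $2.1$. When $\beta(q)=0$, or when no critical energy is regular, we claim only the exponent.
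\end{rmk}

Section~\ref{sec:prelim} sets up coordinates near a critical energy. Section~\ref{sec:decay} isolates the energies that carry the moments, and Section~\ref{sec:lemmas} computes the Green's function at those energies. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:dimer} and \ref{thm:exp} in Section~\ref{sec:last}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Model Set-up}\label{sec:model}

Let $\nu$ be a probability measure on $\bigcup_{j=1}^m[-V_{\max},V_{\max}]^j$, with mean word length $\bar m$. The words $\omega_j$, $j\neq0$, are independent with law $\nu$. They are independent of the pair $(\omega_0,\iota)$, whose law is
$$\PP[\omega_0\in A,\ \iota=i]=\bar m^{-1}\nu(A\cap\{|w|\ge i\}),\qquad 1\le i\le m .$$
The potential is the concatenation of the $\omega_j$, placed so that $V_\omega(0)$ is the $\iota$th letter of $\omega_0$. It is stationary and ergodic \cite{DSS}. Expectations of quantities indexed by a single word $w$ refer to $\nu$.

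Let $n_j$ be the last site of $\omega_j$. Let $Y$ be multiplication by the function that equals $j$ on the sites of $\omega_j$ for $j\geq1$ and vanishes elsewhere. The reflection $n\mapsto-n$ produces the model with reversed words, so it suffices to study $M_q^+$. We recall the deterministic ballistic bound $M_q(t)\le C(1+t)^q$.

\subsection{Basic Definitions and Notations}

Throughout, $T$ is large, $\eta=1/T$, and $z=E+i\eta$ unless stated otherwise. Constants $c,C$ depend only on the model and on $q$. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. Put $\Sigma=[-V_{\max}-3,V_{\max}+3]$.

For a sequence $u$, write $\mathbf u_n=(u(n+1),u(n))^{\top}$ and $U_j=\mathbf u_{n_j}$.

\begin{defn}
The \emph{flux} is the Hermitian form $F(U,U')=\frac i2\det(U,\overline{U'})$ on $\mathbb C^2$. We write $F(U)=F(U,U)$, $F_j(u,u')=F(U_j,U'_j)$ and $F_j(u)=F(U_j)$.
\end{defn}

The flux is invariant under $SL(2,\R)$. If $u,u'$ solve the eigenvalue equation at the site $n$ with complex energies $z,z'$, then
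\begin{equation}\label{eq:green}
F(\mathbf u_{n-1},\mathbf u'_{n-1})-F(\mathbf u_n,\mathbf u'_n)=\frac{z-\bar z'}{2i}\,u(n)\overline{u'(n)} .
\end{equation}
Let $u_z$ and $u_z^-$ be non-zero solutions that are square summable at $+\infty$ and $-\infty$ respectively. Then $F_j(u_z)=\eta\sum_{n>n_j}|u_z(n)|^2$ is positive and non-increasing in $j$, while $F_j(u_z^-)<0$. The vector $G_z=(H_\omega-z)^{-1}\delta_0$ satisfies
\begin{equation}\label{eq:G}
G_z(n)=\frac{u_z^-(0)\,u_z(n)}{\det(U_0,U_0^-)},\qquad n\ge0 .
\end{equation}
For $N\geq0$ put
\begin{equation}\label{eq:J}
\JJ_N(z,z')=F_N(G_z,G_{z'})=\frac{z-\bar z'}{2i}\sum_{n>n_N}G_z(n)\overline{G_{z'}(n)} .
\end{equation}
For $S\subset\R$ and $t\in\R$ define
$$\varphi^S_t=\frac1{2\pi i}\int_Se^{-itE}G_z\,dE .$$
By Fourier inversion, $\varphi_t^{\R}(n)=e^{-\eta t}\psi_t(n)$ for $t>0$ and $n\ne0$. We measure the contribution of $S$ by
$$\mm(S)=\sup_t\|\varphi_t^S\|^2+\eta\int_S\|G_z\|^2dE,\qquad
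\rr(S)=\sup_t\|Y^{q/2}\varphi_t^S\|^2+\eta\int_S\|Y^{q/2}G_z\|^2dE .$$

\subsection{Transfer Matrices and the Lyapunov Exponent}\label{sec:transfer}

Let $\TT_w(z)$ be the transfer matrix across $w$, so that $U_j=\TT_{\omega_j}(z)U_{j-1}$. These i.i.d. matrices have Lyapunov exponent $\bar m\gamma(z)$, where $\gamma$ is the exponent per site. A word can be recovered from the polynomial $\TT_w(\cdot)$ by a continued fraction expansion. Hence $\TT_{w_0}(E)$ and $\TT_{w_1}(E)$ commute for only finitely many $E$, and there are finitely many critical energies.

Differentiating \eqref{eq:green} gives, for real $f$,
\begin{equation}\label{eq:mono}
\det(f,\TT_w^{-1}\partial_E\TT_wf)=-\sum_{n\in w}u(n)^2,
\end{equation}
where $u$ is the solution that enters $w$ with data $f$.

\emph{Elliptic energies.} The matrices $\TT_w(E_c)$ have a common eigenvector $e$ with $F(e)=1$. It is unique up to a phase unless they all equal $\pm I$. In that case all words have length at least two, so by \eqref{eq:mono} the traceless matrix $\E[\TT_w^{-1}\partial_E\TT_w]$ has no real eigenvector, and we take $e$ to be its eigenvector of flux one. Let $\phi$ be the solution at $E_c$ with $U_0=e$, and put $b=2/\E|\phi(0)|^2$.

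\emph{Parabolic energies.} Choose the common basis $f_1,f_2$ with determinant one, and let $\phi$ be the solution at $E_c$ with $U_0=f_1$. Put $\kappa_w=\sum_{n\in w}\phi(n)^2$, $\bar\kappa=\E\kappa_w>0$ and $\bar\alpha=\E\alpha_w$. For $0<k\le1$ we use the \emph{$k$-frame} $U=k^{-1/2}x_1f_1+k^{1/2}x_2f_2$, as in \cite{DG,DKS}. By \eqref{eq:mono}, in this frame and for small complex $\epsilon$,
\begin{equation}\label{eq:frame}
\pm\TT_w(E_c+\epsilon)=I+\begin{pmatrix}0&k\alpha_w\\-\epsilon\kappa_w/k&0\end{pmatrix}+O\big(|\epsilon|+|\epsilon|^2/k\big).
\end{equation}
If $\bar\alpha\ne0$, put $b=\bar m^2/(\bar\alpha\bar\kappa)$.

For a regular energy of either kind, set
$$W=\frac{|\phi(0)|^2}{\E|\phi(0)|^2},\qquad E(k)=E_c+bk^d,\qquad v=v(k)=d|b||k|^{d-1}.$$
Here $k$ is small, of either sign if $d=1$ and positive if $d=2$. When $d=2$ we call $\{E_c-bk^2\}$ the \emph{gap side} of $E_c$. When $d=1$, the $k$-frame means the standard basis. In both cases $\TT_w(E(k))$, written in the $k$-frame, is a polynomial in $k$.

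\begin{lem}\label{lem:normal}
Let $E_c$ be regular. There are vectors $e(k)$ of flux one, whose coordinates in the $k$-frame are analytic at $k=0$, such that the matrix of $\TT_w(E(k))^{-1}$ in the basis $e(k),\overline{e(k)}$ is
$$A_w=\frac1{\sqrt{1-|\xi_w|^2}}\begin{pmatrix}e^{i\theta_w}&0\\0&e^{-i\theta_w}\end{pmatrix}\begin{pmatrix}1&\xi_w\\ \bar\xi_w&1\end{pmatrix},$$
with $\theta_w(k)$, $\xi_w(k)$ analytic uniformly in $w$. There are $g>0$ and an integer $r\ge1$ such that, with $\sigma^2=2\bar mgk^{2r}$:
\begin{enumerate}
\item[(a)] $\E[\xi_w/(1-|\xi_w|^2)]=0$, $|\xi_w|\le C\sigma$, and $\E|\xi_w|^2=\sigma^2(1+O(k))$;
\item[(b)] the solution $\phi_k$ at $E(k)$ with $U_0=e(k)$ satisfies $v|\phi_k(0)|^2=2W+O(k)$;
\item[(c)] the matrix of $\TT_w(E(k)+\zeta)^{-1}$ is $A_w(I+\zeta D_w+O(|\zeta|^2/v))$, where $\|D_w\|\le C/v$, the diagonal of $D_w$ is $(-ip_w/2,\,ip_w/2)$, and $\E p_w=2\bar mv^{-1}(1+O(k))$;
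\item[(d)] $\E\theta_w'(0)\ne0$;
\item[(e)] $\gamma(E(k))=gk^{2r}(1+O(|k|^{1/2}))$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the $k$-frame. If $d=1$, let $e(0)=e$. If $d=2$, then $\pm\TT_w(E(k))=I+kP_w+O(k^2)$, where $\E P_w=\left(\begin{smallmatrix}0&\bar\alpha\\-b\bar\kappa&0\end{smallmatrix}\right)$ has eigenvalues $\pm i\bar m$. Let $e(0)$ be its eigenvector of flux one. Its first coordinate has squared modulus $|\bar\alpha|/\bar m$.

Consider the map $\mathcal S_k:\mathsf q\mapsto\E[\mathsf q\circ\TT_w(E(k))^{-1}]$ on real quadratic forms, and the form $\mathsf q_0(ae(0)+\overline{ae(0)})=|a|^2$. The eigenvalues of $\mathcal S_0$ are $1$, with eigenvector $\mathsf q_0$, and $\E e^{\pm2i\theta_w(0)}$. So $1$ is simple unless all the matrices equal $\pm I$ at $k=0$. In that case $(\mathcal S_k-1)/k$ is analytic. At $k=0$ it is the action of a non-zero infinitesimal rotation, so $0$ is a simple eigenvalue with eigenvector $\mathsf q_0$. In both cases we obtain an analytic family of positive definite eigenvectors $\mathsf q_k$ of $\mathcal S_k$. Choose $e(k)$ analytic, of flux one, and such that $\mathsf q_k(ae(k)+\overline{ae(k)})$ is a multiple of $|a|^2$.

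Every element of $SL(2,\R)$ has the stated form in this basis, and the eigenvector equation gives the first claim of (a). We have $\xi_w(0)=0$. Let $r$ be the order of the first Taylor coefficient of $\xi_w$ that is not almost surely zero. It exists, since otherwise every $E(k)$ would be elliptic. This gives the rest of (a) and defines $g$.

Part (b) follows from the definitions of $b$ and $e(0)$. In (c), the condition number of the basis is at most $C/v$, and $D_w$ is traceless. By \eqref{eq:green}, its first diagonal entry is $-\frac i2\sum_{n\in w}|u(n)|^2$, where $u$ leaves $w$ with data $e(k)$. Thus $\E p_w=\bar m\,\E|\phi_k(0)|^2$, and (b) applies. For (d), note that $A_w(0)$ is diagonal, so the motion of the basis does not contribute to the diagonal of $A_w^{-1}\partial_kA_w$ at $k=0$. Hence $|\E\theta'_w(0)|=\bar m$, by (c) if $d=1$ and by the form of $\E P_w$ if $d=2$.

For any real $\Theta_w$ and $\chi=\E e^{i\Theta_w}$ we have $\E|e^{i\Theta_w}-1|^2\le2|1-\chi|$. Since $\E\xi_w=O(\sigma^3)$ by (a), it follows that
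\begin{equation}\label{eq:center}
|\E[e^{i\Theta_w}\xi_w]|+|\E[e^{i\Theta_w}\bar\xi_w]|\le C\big(\sigma|1-\chi|^{1/2}+\sigma^3\big).
\end{equation}
Real lines correspond to the vectors $(1,\rho)$ with $|\rho|=1$, on which $A_w$ acts by $\rho\mapsto e^{-2i\theta_w}(\rho+\bar\xi_w)/(1+\xi_w\rho)$. By Furstenberg's formula \cite{FK}, the Lyapunov exponent is the mean logarithmic expansion with respect to some stationary measure $\pi$. That is,
$$\bar m\gamma=\int\E\log\frac{|1+\xi_w\rho|}{\sqrt{1-|\xi_w|^2}}\,d\pi=\tfrac12\E|\xi_w|^2-\tfrac12\Re\Big(\E\xi_w^2\int\rho^2d\pi\Big)+O(\sigma^3).$$
Let $\chi=\E e^{-4i\theta_w}$. Stationarity and \eqref{eq:center} give $(1-\chi)\int\rho^2d\pi=O(\sigma|1-\chi|^{1/2}+\sigma^2)$. Moreover $|1-\chi|\ge c|k|$, because if $\chi(0)=1$ then $\chi'(0)=-4i\E\theta_w'(0)\neq0$. So $\int\rho^2d\pi=O(|k|^{1/2})$, which proves (e).
\end{proof}

\begin{rmk}
Part (e) is a version of the Pastur--Figotin expansion \cite{PF,JSS,DKS}. Reversing a word replaces $\TT_w$ by $\mathsf P\TT_w^{-1}\mathsf P$, where $\mathsf P$ exchanges the two coordinates. The reflected model therefore has the same $d,b,W,r,g$. If $\tilde e(k)$ is its basis vector, then $e^-(k)=\mathsf P\overline{\tilde e(k)}$ agrees in the $k$-frame with $e(k)$, up to a constant phase and an error $O(k)$.
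\end{rmk}

To each regular energy we associate the scales
$$K=T^{-1/h},\qquad L=K^{-2r}=K^{d-1}T .$$
Note that $KL^q=T^{\beta_{E_c}(q)}$, $1/L\le K^2$ and $K^d\geq T^{-2/3}$.

\section{Decay Estimates}\label{sec:decay}

In this section we show that only the energies $E(k)$ with $|k|$ close to $K$ contribute to the moments. We can afford to lose arbitrarily small powers of $T$, because the computation in Section~\ref{sec:lemmas} gains a fixed power.

\begin{lem}\label{lem:mass}
For $S\subset\Sigma$ we have $\mm(S)\le C\log^2T$. If $E_c$ is critical, $\eta\le\epsilon\le1$ and $S\subset[E_c-\epsilon,E_c+\epsilon]$, then $\E\mm(S)\le C\epsilon^a\log^2T$, where $a=1/d$ if $E_c$ is regular and $a=2/3$ if it is balanced.
\end{lem}

\begin{proof}
Both $(\int_S|x-z|^{-1}dE)^2$ and $\eta\int_S|x-z|^{-2}dE$ are at most $C\log^2T$. In the second situation they are at most $C\log^2T\cdot\epsilon^2/((x-E_c)^2+\epsilon^2)$. Integrate against the spectral measure of $\delta_0$, whose mean is the density of states $d\mathcal N$. The Thouless formula $\gamma(z)=\int\log|z-x|\,d\mathcal N(x)$ \cite{PF} and $\gamma(E_c)\geq0$ give
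$$\int\frac{\epsilon^2\,d\mathcal N(x)}{(x-E_c)^2+\epsilon^2}\le\int\log\Big(1+\frac{\epsilon^2}{(x-E_c)^2}\Big)d\mathcal N(x)\le2\gamma(E_c+i\epsilon).$$
In the elliptic case $\|\TT_w(E_c+i\epsilon)\|\le1+C\epsilon$ in the basis $e,\bar e$. In the parabolic case \eqref{eq:frame} with $k=\epsilon^{1/2}$ bounds this norm by $1+C\epsilon^{1/2}$. In the balanced case \eqref{eq:frame} with $k=\epsilon^{1/3}$ gives $\E|\TT_wx|^2\le(1+C\epsilon^{2/3})|x|^2$. Hence $\gamma(E_c+i\epsilon)\le C\epsilon^a$.
\end{proof}

Near a regular energy, $Z_j=(Z_j^+,Z_j^-)$ denotes the coordinates of $U_j$ in the basis $e(k),\overline{e(k)}$. Thus $F_j=|Z_j^+|^2-|Z_j^-|^2$. The norm of $Z_j$ is comparable to the norm in the $k$-frame, so
\begin{equation}\label{eq:ZU}
cv|U_j|^2\le|Z_j|^2\le Cv^{-1}|U_j|^2,\qquad |F_j|\le Cv^{1/2}|U_j||Z_j| .
\end{equation}
The next lemma expresses the fact that waves travel with speed $O(v)$.

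\begin{lem}\label{lem:window}
Let $E_c$ be regular and $k$ small. There are $B\le1/|k|$ and events $\mathcal G_j$, determined by $\omega_{j+1},\dots,\omega_{j+B}$, with $\PP[\mathcal G_j]\ge1-2e^{-c/|k|}$ and the following property. On $\mathcal G_j$, every solution on these words with $|z-E_c|\le2|b||k|^d$ satisfies
$$|Z_j|^2\le Cv\,(|U_j|^2+|U_{j+B}|^2).$$
Consequently, on $\mathcal G_1\cap\dots\cap\mathcal G_n$,
\begin{equation}\label{eq:absorb}
F_0(u_z)-F_{n+B+1}(u_z)\ge\frac{c\eta}v\sum_{j=1}^n|Z_j|^2 .
\end{equation}
\end{lem}

\begin{proof}
For $d=1$ take $B=0$. For $d=2$ let $B=\lfloor\delta/k\rfloor$, with $\delta$ small and fixed. Let $\mathcal G_j$ be the event that $\alpha=\sum_{i=j+1}^{j+B}\alpha_{\omega_i}$ satisfies $|\alpha|\ge B|\bar\alpha|/2$. Hoeffding's inequality gives the probability bound. By \eqref{eq:frame}, the coordinates $x(j)$ of $U_j$ in the $k$-frame obey
$$\pm x_1(j+B)=x_1(j)+k\alpha\,x_2(j)+O(\delta^2+k)|x(j)| .$$
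So on $\mathcal G_j$ we have $|x(j)|\le C(|x_1(j)|+|x_1(j+B)|)$, and $|x_1|\le Ck^{1/2}|U|$ gives the first claim. The left side of \eqref{eq:absorb} is at least $\frac\eta2\sum_{j=1}^{n+B}|U_j|^2$, which gives the second.
\end{proof}

\begin{lem}\label{lem:halve}
Let $E'\in\R$ with $|z-E'|\le3\eta$. If the transfer matrix at $E'$ across a block of words has norm at least $T^2$, then the flux of $u_z$ decreases by a factor of at least two across the block.
\end{lem}

\begin{proof}
Write $u=u_z$ and $\mathsf F_n=F(\mathbf u_n)$. For a real solution $f$ at $E'$ let $\mathsf W_n=\det(\mathbf f_n,\mathbf u_n)$. Expanding $\mathbf f_n$ in the basis $\mathbf u_n,\overline{\mathbf u_n}$ gives
$$|f(n+1)|\le|\mathsf W_n||u(n+1)|/\mathsf F_n,\qquad |\mathbf f_n|\le|\mathsf W_n||\mathbf u_n|/\mathsf F_n .$$
By \eqref{eq:green},
$$|\mathsf W_{n+1}|\le|\mathsf W_n|\Big(1+3\,\frac{\mathsf F_n-\mathsf F_{n+1}}{\mathsf F_n}\Big)\le|\mathsf W_n|\Big(\frac{\mathsf F_n}{\mathsf F_{n+1}}\Big)^3 .$$
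Also $|\mathbf u_n|^2\le C|\mathbf u_{n+1}|^2\le CT\mathsf F_n$. Hence $|\mathbf f_{n'}|\le CT(\mathsf F_n/\mathsf F_{n'})^{7/2}|\mathbf f_n|$ for $n<n'$, and the claim follows for large $T$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $\mu$ be a probability measure on $SL(2,\R)$. Suppose that either
\begin{enumerate}
\item[(i)] its support has no invariant line and lies in no compact group, or
\item[(ii)] its support is compact and has a common real eigenvector, with eigenvalues not all $\pm1$.
\end{enumerate}
Then there is $c>0$ such that for every $A>1$ there are $n$ and an open set $\mathcal O$ with $\mu^{*n}(\mathcal O)>c$, for which any product of $j$ elements of $\mathcal O$ has spectral radius at least $A^j$.
\end{lem}

\begin{proof}
Given a basis, let $\mathcal O$ consist of the matrices $X$ with $|X_{11}|>2A$ whose other entries are smaller in modulus than $|X_{11}|/10$. These preserve the cone $|x_2|\le|x_1|$ and multiply $|x_1|$ by at least $A$ there. This gives the claim on products. It remains to choose $n$ and the basis. Let $X_n$ be the random walk with steps $\mu$.

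In case (ii), $X_n$ is triangular, and the logarithm of the modulus of a diagonal entry is a non-zero random walk. For large $n$, a fixed diagonal entry exceeds $10A$ in modulus with probability at least $1/3$. Order the basis accordingly, and rescale it to make the off-diagonal entry small.

In case (i), the semigroup generated by the support is unbounded, since a compact subsemigroup of a group is a group. Hence $\sup_n\|X_n\|=\infty$ almost surely. It follows that for every $A'>1$ some $n$ has $\PP[\|X_n\|>A']\ge1/3$. Otherwise, stopping when the norm first exceeds $A'^2$ would give $\liminf_n\PP[\|X_n\|>A']\ge2/3$.

For each matrix $R$ of rank one and norm one, irreducibility gives a product $X_R$ of elements of the support, possibly empty, with $\operatorname{tr}(X_RR)\ne0$. Take $\mathcal O$ in a basis of eigenvectors of $X_RR$. Then $X'X\in\mathcal O$ whenever $X'$ is near $X_R$, $X/\|X\|$ is near $R$, and $\|X\|\ge C_RA$. These neighborhoods do not depend on $A$. Finitely many of them cover $X/\|X\|$ for all $X\in SL(2,\R)$ of large norm, and the pigeonhole principle finishes the proof.
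\end{proof}

Fix small disjoint neighborhoods of the critical energies. Put $\ell(E)=1$ on the rest of $\Sigma$, and inside them put
$$\ell(E)=\begin{cases}\max(|k|,K)^{-2r}&\text{if $E_c$ is regular and }E=E(k),\\
\max(|E-E_c|,\eta)^{-1/2}&\text{if $E$ is on the gap side of $E_c$},\\
\max(|E-E_c|,\eta)^{-2/3}&\text{if $E_c$ is balanced}.\end{cases}$$

\begin{lem}\label{lem:decay}
For every $\delta>0$, all large $T$, all $E\in\Sigma$ and all $N\geq0$,
$$\E\|1_{Y>N}G_z\|^2\le2T^2\exp\big(-N/(T^\delta\ell(E))\big).$$
\end{lem}

\begin{proof}
We have $\|1_{Y>N}G_z\|^2\le T^2F_N(u_z)/F_0(u_z)$. Suppose that an event of probability $P$, determined by $n$ consecutive words, forces the flux to halve across them. By monotonicity and independence, $\E[F_N/F_0]\le(1-P/2)^{\lfloor N/n\rfloor}$. So it suffices to find such an event with $2n/P\le T^\delta\ell(E)$.

\emph{Case 1: $E=E(k)$ with $|k|\le K$.} Apply \eqref{eq:absorb} with parameter $K$ and $n=\lceil CL\rceil$. Since $|Z_j|^2\ge F_{n+B+1}$ and $\eta/v(K)\geq c/L$, the flux halves with probability close to one.

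\emph{Case 2: $E=E(k)$ with $|k|\ge K$.} Let $n=\lceil24\sigma^{-2}\log T\rceil$ and $X=\log\|A_{\omega_1}\cdots A_{\omega_n}\|\geq0$. Subadditivity and Lemma~\ref{lem:normal}(e) give $\E X\ge n\sigma^2/4$. By Lemma~\ref{lem:normal}(a), $\E[A_w^*A_w]=(1+O(\sigma^2))I$. Thus $\E e^{2X}\le2e^{Cn\sigma^2}$, and so $\E X^2\le C(n\sigma^2)^2$. By the Paley--Zygmund inequality, $X\ge3\log T$ with probability at least $c$. The change of basis costs less than a factor $T$, so Lemma~\ref{lem:halve} applies.

\emph{Case 3: the remaining energies near a parabolic $E_c$.} By Lemma~\ref{lem:halve}, we may work at a real energy $E_c+\epsilon$ on the same side, with $|\epsilon|=\max(|E-E_c|,\eta)$. We claim that as $\epsilon\to0$ from one side, the product of $\lfloor\ell(E)\rfloor$ word matrices, in a suitable frame and up to sign, converges in law to a measure covered by Lemma~\ref{lem:cone}.

On the gap side use \eqref{eq:frame} with $k=|\epsilon|^{1/2}$. By the law of large numbers, the limit is the hyperbolic matrix $\exp\left(\begin{smallmatrix}0&\bar\alpha\\ \bar\kappa\operatorname{sgn}\bar\alpha&0\end{smallmatrix}\right)$, so (ii) holds.

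In the balanced case use $k=|\epsilon|^{1/3}$. The limit is the time-one map of
$$dx_1=x_2\,d\mathsf B,\qquad dx_2=\mp\bar\kappa\,x_1\,ds,$$
where $\mathsf B$ is a Brownian motion of variance $\E\alpha_w^2>0$. Indeed, in the variables $(x_1-\mathsf Bx_2,x_2)$ this is a linear ordinary differential equation depending continuously on the path $\mathsf B$. The same substitution applies to the discrete product, so Donsker's theorem and the law of large numbers give the convergence. Linear paths show that the support contains $\exp\left(\begin{smallmatrix}0&a\\ \mp\bar\kappa&0\end{smallmatrix}\right)$ for every real $a$, so (i) holds.

Take $c$ from Lemma~\ref{lem:cone}, and choose $A$ so large that $c^j\ge cT^{-\delta/2}$ for $j=\lceil2\log T/\log A\rceil$. Since $\mathcal O$ is open, the bound $\mu^{*n}(\mathcal O)>c$ persists for $|\epsilon|$ below a threshold depending only on $\delta$. The event that $j$ consecutive blocks lie in $\mathcal O$ is then as required.

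\emph{Case 4.} The energies not yet covered lie in a compact set of non-critical energies, which depends only on $\delta$. At each of them the law of $\TT_w(E)$ satisfies (i) or (ii). The preceding paragraph then applies on a neighborhood of that energy, and compactness finishes the proof.
\end{proof}

Suppose that $\ell\le\ell_0\le T$ on $S\subset\Sigma$. By Lemma~\ref{lem:decay}, for any $\delta>0$ the region $Y>T^\delta\ell_0$ contributes negligibly to $\E\rr(S)$. Therefore
\begin{equation}\label{eq:piece}
\E\rr(S)\le(T^\delta\ell_0)^q\,\E\mm(S)+\text{a negligible term}.
\end{equation}
Call a regular energy \emph{dominant} if $\beta_{E_c}(q)=\beta(q)>0$. For such an energy and $\Lambda\geq2$ put
$$S_{E_c}=\{E(k):K/\Lambda\le|k|\le\Lambda K\}.$$
For $q\ge1$ we have $\beta_{E_c}(q)\ge(2q-1)/3>\frac23(q-1)$. So under the hypotheses of Theorem~\ref{thm:main}(a) a dominant energy exists.

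\begin{lem}\label{lem:reduce}
For every $\delta>0$ and large $T$, $\E\rr(\R)\le T^{\beta(q)+\delta}$. Under the hypotheses of Theorem~\ref{thm:main}(a) there is also $c_1>0$, independent of $\delta$, such that for $2\le\Lambda\le T^{c_1}$,
$$\E\,\rr\Big(\R\setminus\bigcup_{E_c\ \mathrm{dominant}}S_{E_c}\Big)\le T^{\beta+\delta}\Lambda^{-c_1}.$$
\end{lem}

\begin{proof}
For $E\notin\Sigma$ the Neumann series gives $\|Y^{q/2}G_z\|\le CE^{-2}$, so $\rr(\R\setminus\Sigma)\le C$. Cut $\Sigma$ into $O(\log T)$ pieces, dyadically around the critical energies. The function $\sqrt\rr$ is subadditive on disjoint unions. By \eqref{eq:piece} and Lemma~\ref{lem:mass}, up to an arbitrarily small power of $T$ the pieces contribute at most:
\begin{enumerate}
\item $k_*^{1-2rq}$ for $\{E(k):k_*\le|k|\le2k_*\}$ with $k_*\ge K$;
\item $k_*L^q$ for $\{E(k):|k|\le k_*\}$ with $k_*=K$ or $k_*=K/\Lambda$;
\item $\max(1,T^{(q-1)/2})$ on a gap side;
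\item $\max(1,T^{2(q-1)/3})$ near a balanced energy;
\item $1$ elsewhere.
\end{enumerate}
Both claims follow, since $2rq>1$ at a dominant energy.
\end{proof}

\section{Lemmas}\label{sec:lemmas}

We first define the limiting objects. For $\Re s>0$ and $l\in\{0,1\}$, Berezinskii's operators act on sequences $(f_a)_{a\ge0}$ by
$$(\mathcal L^l_sf)_a=a^2(f_{a-1}-f_a)+(a+l)^2(f_{a+1}-f_a)-s(2a+l)f_a .$$
Put
$$R_a(s)=\int_0^\infty e^{-u}\Big(\frac u{u+2s}\Big)^adu .$$
Then $R_0=1$, $|R_a|\le\min(1,(2a\Re s)^{-1})$, and an integration by parts gives $\mathcal L_s^0R=0$.

Let $(\mathsf n_x)_{x\geq0}$ be the Markov chain that jumps from $a$ to $a+1$ at rate $(a+1)^2$ and to $a-1$ at rate $a^2$. It does not explode, since its drift $2a+1$ is linear. Put
$$Q_a(x,s)=\mathbf E_a\Big[\big(R_{\mathsf n_x}(s)-R_{\mathsf n_x+1}(s)\big)\exp\Big(-s\int_0^x(2\mathsf n_u+1)\,du\Big)\Big].$$
Then $\partial_xQ=\mathcal L_s^1Q$. The function $1/(a+1)$ is superharmonic for the chain, so
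\begin{equation}\label{eq:RQ}
|R_a(s)|+|Q_a(x,s)|\le C\,\frac{1+1/\Re s}{a+1}.
\end{equation}
Finally, define
\begin{equation}\label{eq:I}
\Phi(x,s)=\sum_{a\ge0}(R_a+R_{a+1})Q_a,\qquad I(q,\beta)=q\int_0^\infty\!\!\int_0^\infty x^{q-1}s^{\beta-1}\Phi(x,s)\,dx\,ds .
\end{equation}
For real $s$ we have $\Phi>0$.

The following conventions hold for the rest of this section.
\begin{enumerate}
\item $E_c$ is regular, $2\le\Lambda\le T^{c_0}$ with $c_0$ a sufficiently small constant, and $0\le N\le\Lambda L$.
\item $X\preceq X'$ means $|X|\le\Lambda^CX'$.
\item A triple $(k,z,z')$ is \emph{admissible} if $K/\Lambda\le|k|\le\Lambda K$, $\Im z=\Im z'=\eta$, and $z,z'$ are within $\Lambda\eta$ of $E(k)$.
\end{enumerate}
For an admissible triple, let $Z_j$ and $Z'_j$ be the coordinates of $u_z$ and $u_{z'}$, and put
$$s=\frac{z-\bar z'}{2i\,v\,gk^{2r}},\qquad\rho=\frac{Z_0^-}{Z_0^+},\qquad\rho'=\frac{Z_0'^-}{Z_0'^+},\qquad\tau_N=\frac{F_N(u_z,u_{z'})}{Z_0^+\overline{Z_0'^+}} .$$
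The quantities $L\sigma^2$, $L\eta/v$, $|s|$, $\Re s$ and their reciprocals are all $\preceq1$. We have $|\rho|,|\rho'|<1$. By \eqref{eq:green} and the Cauchy--Schwarz inequality, $|\tau_N|\le\Lambda$. Write $y=(1-|\rho|^2)^{-1}$, and define $y'$ likewise.

\begin{lem}\label{lem:y}
For an admissible triple, $\E y^6\preceq1$ and $\E|\tau_{N+1}-\tau_N|\preceq1/L$.
\end{lem}

\begin{proof}
Let $\tilde A_w$ be the matrix of $\TT_w(z)^{-1}$. For a unit vector $Z$, Lemma~\ref{lem:normal}(a) and (c) give $|\tilde A_wZ|^2=1+X$ with $X\preceq L^{-1/2}$ and $\E X\preceq1/L$. Hence $\E|\tilde A_wZ|^{12}\le1+\Lambda^C/L$. It follows that $\Pi_j=\|\tilde A_{\omega_1}\cdots\tilde A_{\omega_j}\|$ satisfies $\E\Pi_j^{12}\le C$ for $j\le n=\lfloor L\Lambda^{-C}\rfloor$.

We have $y\le|Z_0|^2/F_0$ and $|Z_j|\ge|Z_0|/\Pi_j$. So on $\mathcal G_1\cap\dots\cap\mathcal G_n$, \eqref{eq:absorb} and Jensen's inequality give
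$$y^6\preceq\Big(\frac1n\sum_{j=1}^n\Pi_j^{-2}\Big)^{-6}\le\frac1n\sum_{j=1}^n\Pi_j^{12}.$$
The complementary event has negligible probability, and always $y\le CT/v$. This proves the first claim.

Let $y_N$ be $y$ evaluated on the words shifted by $N$. Then $|Z_N|^2\le2y_NF_N\le2y_N|Z_0^+|^2$. By \eqref{eq:green} and \eqref{eq:ZU}, $|\tau_{N+1}-\tau_N|\preceq(\eta/v)(y_Ny_N')^{1/2}$, which proves the second claim.
\end{proof}

Set $J=\lfloor K^{-1/16}\rfloor$. Call a pair $(k_1,k_2)$ \emph{non-resonant} if
$$\chi=\E e^{i\Theta_w},\qquad\Theta_w=-2j_1\theta_w(k_1)-2j_2\theta_w(k_2),$$
satisfies $|1-\chi|\ge K^{3/2}$ for all integers with $0<\max(|j_1|,|j_2|)\le2J$, and the same holds for the reflected model.

\begin{lem}\label{lem:res}
The resonant pairs with $|k_1|,|k_2|\le\Lambda K$ have Lebesgue measure $\preceq K^{2+3/8}$.
\end{lem}

\begin{proof}
Fix $j_1,j_2$ with, say, $j_1\ne0$, and fix $k_2$. If $|1-\chi|<K^{3/2}$ for one $k_1$, then $|1-\chi|\le CJ\Lambda K=o(1)$ for all $|k_1|\le\Lambda K$. Then $\E|e^{i\Theta_w}-1|^2=o(1)$, and so $\partial_{k_1}\chi=-2ij_1(\E\theta_w'(0)+o(1))$. By Lemma~\ref{lem:normal}(d), the bad values of $k_1$ have measure $O(K^{3/2})$. Integrate over $k_2$ and sum over the $O(J^2)$ choices of $j_1,j_2$.
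\end{proof}

In the next lemma we write $Q^0_a(x,s)=R_a(s)$ and $Q^1=Q$.

\begin{lem}\label{lem:moments}
Take two admissible triples, indexed by $i=1,2$, with $(k_1,k_2)$ non-resonant. For $l\in\{0,1\}$ and $0\le a_i,a_i'\le J$,
$$\E\prod_{i=1,2}\tau_{i,N}^{\,l}\,\rho_i^{a_i}\,\overline{\rho_i'}^{\,a_i'}-\prod_{i=1,2}\delta_{a_ia_i'}\,Q^l_{a_i}(\sigma_i^2N,s_i)\preceq K^{1/16}.$$
The same holds for each of the two factors separately.
\end{lem}

\begin{proof}
We treat two factors; for one factor, omit the other throughout. Denote the expectation by $X_{\mathbf a}(N)$, and call $(j_1,j_2)=(a_1-a_1',a_2-a_2')$ the \emph{charge} of $\mathbf a$.

\emph{Step 1: removing one word.} A star denotes a quantity computed from $\omega_2,\omega_3,\dots$ in place of $\omega_1,\omega_2,\dots$. Starred quantities are independent of $\omega_1$ and have the same joint law as unstarred ones. For each triple,
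$$\rho_*=Z_1^-/Z_1^+,\qquad\tau_{N+1}=(Z_1^+/Z_0^+)\,\overline{(Z_1'^+/Z_0'^+)}\;\tau_{N*}.$$
Let $\zeta=z-E(k)$, and let $\theta,\xi,p$ refer to $\omega_1$. Insert Lemma~\ref{lem:normal}(c) into $Z_0=\tilde A_{\omega_1}Z_1$ and expand. For $a\le2J$ we get
\begin{equation}\label{eq:step}
\begin{split}
e^{i(2a+l)\theta}\Big(\frac{Z_1^+}{Z_0^+}\Big)^l\rho^a={}&\rho_*^a+a\bar\xi\rho_*^{a-1}-(a+l)\xi\rho_*^{a+1}\\
&+\Big(\frac{i(2a+l)\zeta p}2-\frac{a^2+(a+l)^2}2|\xi|^2\Big)\rho_*^a+\mathcal R+\mathcal R'.
\end{split}
\end{equation}
Here $\mathcal R'\preceq J^3L^{-3/2}$. The term $\mathcal R$ is a combination of $\rho_*^{a\pm1}$ and $\rho_*^{a\pm2}$ with coefficients $\preceq J^2/L$ that depend only on $\omega_1$. No negative powers occur. For $\zeta=0$, \eqref{eq:step} is the Taylor expansion of $(1-|\xi|^2)^{l/2}(\rho_*+\bar\xi)^a(1+\xi\rho_*)^{-a-l}$.

Multiplying four such expansions, two of them conjugated, expresses $X_{\mathbf a}(N+1)$ through the $X_{\mathbf b}(N)$. The phases combine to $e^{i\Theta_{\omega_1}}$.

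\emph{Step 2: non-zero charge.} Apply \eqref{eq:center} to the terms linear in $\xi$ or $\bar\xi$. This gives
$$X_{\mathbf a}(N+1)-\chi X_{\mathbf a}(N)\preceq JL^{-1/2}|1-\chi|^{1/2}+J^2/L .$$
By Lemma~\ref{lem:y}, $X_{\mathbf a}(N+1)-X_{\mathbf a}(N)\preceq1/L$. Divide by $|1-\chi|\ge K^{3/2}$ and use $1/L\le K^2$. For exponents up to $2J$ we obtain
\begin{equation}\label{eq:charged}
X_{\mathbf a}(N)\preceq JK^{1/4}.
\end{equation}

\emph{Step 3: zero charge.} Write $f_{a_1a_2}(N)$ for $X_{\mathbf a}(N)$. Now $\Theta_w=0$. The linear terms contribute $\preceq JL^{-3/2}$, since $\E\xi=O(\sigma^3)$. By \eqref{eq:charged}, the second order terms of non-zero charge contribute $\preceq J^3K^{1/4}/L\le K^{1/16}/L$. These include the terms $\mathcal R$ and all products of linear terms from different triples. The remaining terms can be read off from \eqref{eq:step}. By Lemma~\ref{lem:normal},
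$$\E|\xi|^2=\sigma^2(1+O(k)),\qquad\tfrac i2(z-\bar z')\,\E p=-\sigma^2s\,(1+O(k)).$$
Hence, for $a_1,a_2<J$,
\begin{equation}\label{eq:rec}
f(N+1)-f(N)-\mathcal Lf(N)\preceq K^{1/16}/L,\qquad\mathcal L=\sigma_1^2\,\mathcal L^l_{s_1}\otimes1+\sigma_2^2\,1\otimes\mathcal L^l_{s_2}.
\end{equation}
The product $Q^l_{a_1}(\sigma_1^2N,s_1)Q^l_{a_2}(\sigma_2^2N,s_2)$ also satisfies \eqref{eq:rec}, because its second derivative in $N$ is $\preceq J^4/L^2$. So the difference $\mathsf d$ between $f$ and this product satisfies \eqref{eq:rec}. On the boundary $\max(a_1,a_2)=J$ we have $\mathsf d\preceq1/J$, by \eqref{eq:RQ}, the bound $|\rho|^J\le2y/J$, and Lemma~\ref{lem:y}.

\emph{Step 4: the maximum principle.} The operator $\mathcal L$ is a Markov generator minus the potential $\mathsf k=\sum_i\sigma_i^2s_i(2a_i+l)$. Its total jump rate $\mathsf r$ is $\preceq J^2/L$.

Let $l=0$. Then $\mathsf d$ does not depend on $N$, and $\mathsf d_{00}=0$. If $|\mathsf d|$ attains its maximum off the boundary at a point other than $(0,0)$, then \eqref{eq:rec} gives $|\mathsf d|\Re\mathsf k\preceq K^{1/16}/L$ there. Since $\Re\mathsf k\ge\Lambda^{-C}/L$ at such a point, we get $\mathsf d\preceq K^{1/16}$ everywhere.

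Let $l=1$. Since $\tau_0=1-\rho\overline{\rho'}$, the case $l=0$ gives $\mathsf d(0)\preceq K^{1/16}$. From $|\mathsf k|\preceq\Re\mathsf k\preceq J/L$ we get $|1-\mathsf r-\mathsf k|\le1-\mathsf r$. Thus $1+\mathcal L$ does not increase the maximum norm. Adding the errors in \eqref{eq:rec} over at most $\Lambda L$ steps gives $\mathsf d(N)\preceq K^{1/16}$.
\end{proof}

\begin{lem}\label{lem:self}
Let $|\varpi|\le\Lambda/2$, $z=E(k)+i\eta$ and $z'=z-\varpi\eta$. For any measurable set $\mathcal K$ of parameters with $K/\Lambda\le|k|\le\Lambda K$,
$$\E\,\Big|\int_{\mathcal K}\big(2v\,\JJ_N(z,z')-W\,\Phi(\sigma^2N,s)\big)\,dk\Big|\preceq K^{1+1/160}.$$
\end{lem}

\begin{proof}
Call the integrand $\Delta(k)$. Normalize $u_z^-$ by $U_0^-=\hat\rho\,e(k)+\overline{e(k)}$. Then $|\hat\rho|<1$, because the flux is negative. By \eqref{eq:G},
$$\JJ_N(z,z')=\frac{u^-_z(0)\,\overline{u^-_{z'}(0)}\;\tau_N}{4\,(1-\rho\hat\rho)\,\overline{(1-\rho'\hat\rho')}} .$$
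With $\phi_0=\phi_k(0)$, we have $u^-_z(0)=\bar\phi_0+\hat\rho\phi_0+O(\Lambda\eta v^{-1/2})$. Hence $v\JJ_N\preceq yy'$, and $\E|\Delta(k)|^2\preceq1$.

Let $\rho_-$ be the analogue of $\rho$ for the reflected model, so that $U^-_{-1}$ is a multiple of $\rho_-e^-(k)+\overline{e^-(k)}$. We transfer across $\omega_0$ and use the remark after Lemma~\ref{lem:normal}. This gives $\hat\rho-\tilde\rho\preceq K$, where $\tilde\rho=\varsigma\rho_-$ and $\varsigma$ is a phase that depends only on $\omega_0$.

Put $J_0=\lfloor K^{-1/80}\rfloor$. Then
$$\frac1{1-\rho\hat\rho}-\sum_{a<J_0}(\rho\tilde\rho)^a\preceq\frac{y^2}{J_0}.$$
By Lemma~\ref{lem:y}, $2v\JJ_N$ therefore differs in $L^2(\PP)$ by $\preceq1/J_0$ from
$$\mathcal P=\frac v2\,\tau_N\,(\bar\phi_0+\tilde\rho\phi_0)\,\overline{(\bar\phi_0+\tilde\rho'\phi_0)}\sum_{a,a'<J_0}(\rho\tilde\rho)^a\,\overline{(\rho'\tilde\rho')}^{\,a'}.$$

Let $(k_1,k_2)$ be non-resonant, and condition on $(\omega_0,\iota)$. The two half-lines are independent, and Lemma~\ref{lem:moments} applies to each. On the right only the terms with $a=a'$ survive. On the left only the part $|\phi_0|^2(1+\tilde\rho\overline{\tilde\rho'})$ of the prefactor then survives, and $\varsigma$ cancels from it. Complex conjugation of $\mathcal P$ exchanges $z$ and $z'$, so the lemma also applies to $\mathcal P_1\overline{\mathcal P_2}$, which has $O(J_0^4)$ terms.

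Write $\Phi_i=\Phi(\sigma_i^2N,s_i)$. By Lemma~\ref{lem:normal}(b) and \eqref{eq:RQ}, the conditional means of $\mathcal P_i$ and $\mathcal P_1\overline{\mathcal P_2}$ are $W\Phi_i$ and $W^2\Phi_1\overline{\Phi_2}$, with errors $\preceq J_0^4K^{1/16}+1/J_0\preceq K^{1/80}$. Thus $\E[\Delta(k_1)\overline{\Delta(k_2)}]\preceq K^{1/80}$. Using Lemma~\ref{lem:res} for the resonant pairs, we conclude that $\E|\int_{\mathcal K}\Delta\,dk|^2\preceq K^{2+1/80}$.
\end{proof}

\section{Transport Asymptotics}\label{sec:main}

Assume the hypotheses of Theorem~\ref{thm:main}(a). Let $c_2>0$ be sufficiently small, and let $T^{c_2/2}\le\Lambda\le T^{c_2}$. We keep the notation $\preceq$. For a dominant $E_c$ define
$$\widehat\Psi_{E_c,\Lambda}(\varpi)=\frac1{4\pi^2d}\,\frac{2i}{\varpi+2i}\int_{1/\Lambda}^{\Lambda}\int_{\Lambda^{-2/q}}^{\Lambda}qx^{q-1}\,\Phi\Big(2\bar mg\varkappa^{2r}x,\ \frac{1-i\varpi/2}{d|b|g\varkappa^h}\Big)dx\,d\varkappa,$$
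$$\Psi_{E_c,\Lambda}(u)=\int_{|\varpi|\le\Lambda_1}e^{-i\varpi u}\,\widehat\Psi_{E_c,\Lambda}(\varpi)\,d\varpi ,$$
where $\Lambda_1$ is a fixed power of $\Lambda$ chosen below. These functions do not otherwise depend on $T$. Put
$$\mathcal F_T(u)=T^{-\beta}e^{-2u}\|Y^{q/2}\psi_{uT}\|^2 .$$

\begin{thm}\label{thm:trunc}
There is $c>0$ such that for large $T$, with sums over the dominant energies,
$$\E\sup_{u>0}\Big|\mathcal F_T(u)-\sum W\Psi_{E_c,\Lambda}(u)\Big|\le\Lambda^{-c},\qquad
\E\Big|\int_0^\infty\mathcal F_T(u)\,du-2\pi\sum W\widehat\Psi_{E_c,\Lambda}(0)\Big|\le\Lambda^{-c}.$$
\end{thm}

\begin{proof}
\emph{Step 1: truncation in space.} Fix a dominant $E_c$, and write $S=S_{E_c}$ and $\varphi_t=\varphi_t^S$. Then $\ell\le L$ on $S$, $T^\beta=KL^q$, and $\E\mm(S)\le C\Lambda K\log^2T$. Let $c_N=(N+1)^q-N^q$ for $\Lambda^{-2/q}L\le N\le\Lambda L$, and $c_N=0$ otherwise. Thus $c_N\preceq L^{q-1}$.

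The function $Y^q-\sum_Nc_N1_{Y>N}$ is non-negative, and it is at most $C\Lambda^{-2}L^q$ where $Y\le\Lambda L$. By Lemma~\ref{lem:decay}, we may therefore replace $Y^q$ by $\sum_Nc_N1_{Y>N}$ in both terms of $\rr(S)$, at an expected cost of at most $T^\beta\Lambda^{-1/2}$. By \eqref{eq:J},
$$\MM(t):=\sum_Nc_N\|1_{Y>N}\varphi_t\|^2=\int e^{-i\varpi t/T}\widehat\MM(\varpi)\,d\varpi,$$
where
$$\widehat\MM(\varpi)=\frac1{4\pi^2}\,\frac{2i}{\varpi+2i}\sum_Nc_N\int_{S\cap(S+\varpi\eta)}\JJ_N(z,z-\varpi\eta)\,dE .$$

\emph{Step 2: high frequencies.} The last formula gives
$$\int e^{-i\varpi t/T}(2-i\varpi)\widehat\MM(\varpi)\,d\varpi=2T\sum_Nc_NF_N(\varphi_t).$$
Use the coordinates $Z$ and Lemma~\ref{lem:window} with $k=\Lambda K$, so that $vT\preceq L$. Outside an event of negligible probability, all $\mathcal G_N$ with $0\le N\le\Lambda L$ occur. In that case Plancherel's theorem gives
$$\int\sum_{N\le\Lambda L}|Z_N(\varphi_t)|^2dt=\frac1{2\pi}\int_S\sum_{N\le\Lambda L}|Z_N(G_z)|^2dE\le CvT\,\mm(S).$$
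By \eqref{eq:ZU},
$$\sum_Nc_N|F_N(\varphi_t)|\preceq L^{q-1}v^{1/2}\,\mm(S)^{1/2}\Big(\sum_{N\le\Lambda L}|Z_N(\varphi_t)|^2\Big)^{1/2}.$$
Using Plancherel's theorem again,
$$\|(2-i\varpi)\widehat\MM\|_{L^2(d\varpi)}\preceq TL^{q-1}v\,\mm(S)\preceq L^q\,\mm(S).$$
On the exceptional event the same bound holds with an extra power of $T$. Hence
$$\E\int_{|\varpi|>\Lambda_1}|\widehat\MM|\,d\varpi\le\Lambda^{C_1}\Lambda_1^{-1/2}T^\beta,$$
with $C_1$ independent of $c_2$. We take $\Lambda_1=\Lambda^{2C_1+2}$.

\emph{Step 3: low frequencies.} For $|\varpi|\le\Lambda_1$, substitute $dE=v\,dk$ and apply Lemma~\ref{lem:self}, with $2\Lambda_1$ in place of $\Lambda$. The set of $k$ with $E(k)\in S\setminus(S+\varpi\eta)$ has measure $\preceq\eta/v\preceq K^2$.

Next put $k=K\varkappa$ and $N=Lx$, and replace the sum over $N$ by an integral. The error is $\preceq T^\beta L^{-1/2}$. Indeed, \eqref{eq:RQ} and $\partial_xQ=\mathcal L^1_sQ$ give $\partial_xQ_a\preceq a+1$, and so $\Phi(x,s)-\Phi(x',s)\preceq|x-x'|^{1/2}$. There are $2/d$ choices for the sign of $k$. We obtain
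$$\E\big|T^{-\beta}\widehat\MM(\varpi)-W\widehat\Psi_{E_c,\Lambda}(\varpi)\big|\preceq K^{1/160}.$$
For small $c_2$, this and Step 2 give $\E\sup_t|T^{-\beta}\MM(t)-W\Psi_{E_c,\Lambda}(t/T)|\le2/\Lambda$.

\emph{Step 4: distinct critical energies.} Let $S,S'$ belong to distinct dominant energies. We bound $\E\sup_t|\langle\varphi^{S'}_t,Y^q\varphi_t^S\rangle|$.

Suppose that $d=d'$. Then $r=r'$, since $\beta_{E_c}(q)$ is strictly increasing in $r$. Truncate $Y^q$ as in Step 1. Since $\operatorname{dist}(S,S')\ge c$, \eqref{eq:J} bounds the truncated term by
$$C\max_Nc_N\int_S\|G_z\|\,dE\int_{S'}\|G_{z}\|\,dE\preceq L^{q-1}K^dT\,\big(\mm(S)\mm(S')\big)^{1/2}.$$
Its expectation is $\preceq L^qK^2=KT^\beta$.

Suppose that $d=2$ and $d'=1$. Then $L/L'=K$. By \eqref{eq:piece} with $2q$ in place of $q$,
$$\E\sup_t\|Y^q\varphi_t^S\|\,\|\varphi_t^{S'}\|\preceq L^q(KK')^{1/2}=K^{q/2}T^\beta .$$

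\emph{Step 5: conclusion.} We have $\mathcal F_T(u)=T^{-\beta}\|Y^{q/2}\varphi^{\R}_{uT}\|^2$. Apply Lemma~\ref{lem:reduce} with $\delta$ much smaller than $c_1c_2$. By the Cauchy--Schwarz inequality, the energies outside the sets $S_{E_c}$ can be discarded at a cost $\Lambda^{-c}$. Together with Steps 1--4 this proves the first estimate. For the second, Plancherel's theorem gives
\begin{equation}\label{eq:abel}
\int_0^\infty e^{-2u}\|Y^{q/2}\psi_{uT}\|^2du=\frac\eta{2\pi}\int\|Y^{q/2}G_z\|^2dE .
\end{equation}
By Lemma~\ref{lem:reduce} and Step 1, the right side equals $2\pi\sum\widehat\MM(0)$ up to an expected error $T^\beta\Lambda^{-c}$. Now use Step 3 with $\varpi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) If $T\le T'\le T^2$, the value $\Lambda=T^{c_2}$ is allowed for both $T$ and $T'$. Theorem~\ref{thm:trunc} then gives $\E\sup_u|\mathcal F_T-\mathcal F_{T'}|\le2T^{-cc_2}$. So $\mathcal F_T$ converges in this norm, at a power rate, to a limit $\mathcal F$. The identity $\mathcal F_T(u)=u^\beta e^{2-2u}\mathcal F_{uT}(1)$ forces $\mathcal F(u)=C'u^\beta e^{-2u}$, for an integrable random variable $C'$. Restricting to $1\le u\le2$, we get
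\begin{equation}\label{eq:Ylimit}
\E\sup_{T\le t\le2T}\big|t^{-\beta}\|Y^{q/2}\psi_t\|^2-C'\big|\le T^{-c}.
\end{equation}

In particular $\E\mathcal F_T(u)\le C(1+u)^\beta e^{-2u}$. Hence $\int\mathcal F_T\,du\to2^{-\beta-1}\Gamma(\beta+1)C'$ in $L^1$. On the other hand, by monotone convergence and the substitution $s=1/(d|b|g\varkappa^h)$,
$$\lim_{\Lambda\to\infty}2\pi\widehat\Psi_{E_c,\Lambda}(0)=\frac{(2\bar mg)^{-q}(d|b|g)^\beta}{2\pi dh}\,I(q,\beta).$$
The second estimate of Theorem~\ref{thm:trunc} now shows that $I(q,\beta)<\infty$ and that $\bar m^qC'=C_q/2$.

It remains to pass from words to sites. Let $\varepsilon=\beta/(2q)$. By Hoeffding's inequality, outside an event of negligible probability, $|n_j-\bar mj|\le j^{3/4}$ for all $j\ge T^\varepsilon$. Then
$$\big|M_q^+(t)-\bar m^q\|Y^{q/2}\psi_t\|^2\big|\le CT^{-\varepsilon/4}\|Y^{q/2}\psi_t\|^2+CT^{\beta/2}.$$
On the exceptional event we use the ballistic bound. With \eqref{eq:Ylimit} this proves the estimate for $M_q^+$, and reflection gives it for $M^-_q$. Almost sure convergence follows from the Borel--Cantelli lemma along $T=2^j$.

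(b) There is $q_0$ such that $\beta(q)=(2rq-1)/h>0$ for all $q\geq q_0$, with $d,r$ as in the statement. Put
$$\mu_t=t^{1/h}\sum_{n>0}|\psi_t(n)|^2\,\delta_{n/t^{2r/h}} .$$
By (a), almost surely $\int x^qd\mu_t\to C_q/2$ for all rational $q>q_0$. Fix such a $q_1$. The bounds on moments of order slightly above and below $q_1$ show that the finite measures $x^{q_1}\mu_t$ are tight on $(0,\infty)$. All their limit points have the same Mellin transform at the rational points of an interval around zero, so they coincide. The negative half-line is treated in the same way and has the same moments.
\end{proof}

\section{The Dimer Model and the Transport Exponents}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:dimer}]
The commutator of the two dimer matrices $\TT_\pm$ is $E^2-\lambda^2$ times a fixed non-zero matrix, so only $\pm\lambda$ can be critical. We treat $E_c=\lambda$; for $-\lambda$, exchange $p$ and $1-p$. We have
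$$\TT_+(\lambda+\epsilon)=-I+\epsilon\begin{pmatrix}0&-1\\1&0\end{pmatrix}+O(\epsilon^2),\qquad\TT_-(\lambda)=\begin{pmatrix}2\lambda&-1\\1&0\end{pmatrix}^2 .$$
Since $\TT_+(\lambda)$ is scalar, $\xi_+$ can be computed to first order in the basis $e(0),\overline{e(0)}$. Lemma~\ref{lem:normal}(a) gives $\xi_-\sim-p\xi_+/(1-p)$, and hence $4gk^2\sim\frac p{1-p}|\xi_+|^2$.

If $\lambda=\cos\vartheta<1$, then $E_c$ is elliptic and $e=(\sin\vartheta)^{-1/2}(e^{-i\vartheta},1)^\top$. We find $|\phi|^2\equiv1/\sin\vartheta$, so $W=1$ and $b=2\sqrt{1-\lambda^2}$. Also $|\xi_+|\sim|\epsilon|\cot\vartheta=2\lambda|k|$. Thus $r=1$ and $g=\lambda^2p/(1-p)$.

If $\lambda=1$, then $E_c$ is parabolic, with $f_1=(1,1)^\top$ and $f_2=(-1,0)^\top$. We find $\phi^2\equiv1$, $\alpha_+=0$, $\alpha_-=-2$ and $\kappa_\pm=2$. So $W=1$ and $b=-1/(1-p)$. In coordinates where $\E P_w$ is antisymmetric, $P_+$ is nilpotent with one entry of modulus $2$, so $|\xi_+|\sim k$. Thus $r=1$ and $g=p/(4(1-p))$.

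Insert these values in Theorem~\ref{thm:main}(a) and add the contributions of $\pm\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
We have $M_q^+(T)\le C(1+\rr(\R))$, so Lemma~\ref{lem:reduce} gives the upper bound. The lower bound is trivial if $\beta(q)=0$, and otherwise follows from Theorem~\ref{thm:main} if there is a regular energy. It remains to show that a balanced energy $E_c$ forces an exponent of at least $\frac23(q-1)$.

Let $|E-E_c|\le\eta$, and use the $k$-frame with $k=T^{-1/3}$. Let $n=2\lfloor\delta k^{-2}\rfloor$, with $\delta$ small and fixed. Consider the event that $W\ge1$ and that
$$\Big|k\sum_{i=1}^j\alpha_{\omega_{\pm i}}-\frac jn\Big|\le\delta\qquad\text{for all $j\le n$ and both signs}.$$
By independence and Donsker's theorem, its probability is bounded below. On this event \eqref{eq:frame} shows that the coordinates of $u_z$ satisfy
$$\pm x_1(j)=x_1(0)+(j/n)\,x_2(0)+O(\delta)|x(0)|,\qquad0\le j\le n .$$
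Therefore
$$F_{n/2}(u_z)\ge c\eta k^{-1}\sum_{n/2<j\le n}|x_1(j)|^2\ge c|x(0)|^2 .$$
In the same way $|F_0(u_z^-)|\ge c|x^-(0)|^2$. Since $|F|\le|x_1||x_2|$, this gives $|x_1^-(0)|\ge c|x^-(0)|$. As $W\geq1$, it follows that $|u_z^-(0)|^2\ge ck^{-1}|x^-(0)|^2$.

The denominator in \eqref{eq:G} is at most $|x(0)||x^-(0)|$, so $\JJ_{n/2}(z,z)\ge c/k$. Integrating over $|E-E_c|\le\eta$ and using \eqref{eq:abel}, we obtain
$$\int_0^\infty e^{-2u}\,\E M_q(uT)\,du\ge c\,\eta k^{-1}n^q\ge c\,T^{2(q-1)/3}.$$
This gives the required lower bound.
\end{proof}

\begin{rmk}
Both kinds of parabolic energy occur for the Anderson model with disorder on every second site. Its words are $(0,V)$, and $\TT_w(0)=-\left(\begin{smallmatrix}1&-V\\0&1\end{smallmatrix}\right)$. The energy $0$ is balanced exactly when $\E V=0$.
\end{rmk}

\end{document}
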